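\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{ex}[thm]{Example}
\newtheorem{cex}[thm]{Counterexample}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
\newcommand{\oF}{\overline F}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}

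\begin{document}

\title{Parametric Geometry of Numbers in the Standard Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solan proved a variational principle for an arbitrary diagonal flow on the space of lattices, using a metric adapted to the flow, and conjectured a formula for the standard Hausdorff dimension. We prove this formula, for every flow, for families of templates that tolerate polylogarithmic errors and whose optimal members have sublinear cusp excursions and a convergent entropy average. For $n=3$ the convergence is not needed. We also show that the formula can fail when the excursions are long.
\end{abstract}
\maketitle

\section{Introduction}

Let $X_n=\SL_n(\RR)/\SL_n(\ZZ)$, let $g_t$ be a diagonal one-parameter subgroup, and let $H$ be the subgroup it expands. Following Schmidt and Summerer \cite{SS} and Roy \cite{Ro}, one describes the successive minima along a trajectory by a piecewise linear object, a template. For flows with two eigenvalues, Das, Fishman, Simmons and Urba\'nski \cite{DFSU} found the Hausdorff dimension of the set of trajectories that follow any given family of templates.

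Every other flow expands $H$ at several rates, and these sets become non-conformal fractals. Solan \cite{Sol} extended the variational principle to all flows by changing the metric on $H$. In the standard metric he obtained an upper bound of Kaplan--Yorke type, and he conjectured that it is the true value. Exact values in the non-conformal case have been found for particular sets.

\begin{center}\small
\begin{tabular}{|l|l|l|l|}
\hline
Paper & flow & sets & metric\\ \hline\hline
\cite{C,CC} & $1-n,1,\dots,1$ & singular vectors & standard\\ \hline
\cite{DFSU} & two eigenvalues & all templates & standard\\ \hline
\cite{LSST,KP,YZ} & one negative weight & singular vectors & standard\\ \hline
\cite{Ya} & the same, $n=3$ & slow divergence & standard\\ \hline
\cite{Mi} & one negative weight & escape of mass & standard\\ \hline
\cite{Sol} & arbitrary & all templates & adapted\\ \hline
this paper & arbitrary & short templates & standard\\ \hline
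\end{tabular}
\end{center}

We prove a variational principle in the standard metric for all diagonal flows (Theorem \ref{thm:vp}). It applies to templates whose excursions near time $t$ last $o(t)$, whatever their shape, and such trajectories need never return to a compact set. The conjecture is false without a restriction on the excursions (Counterexample \ref{cex}).

The conjecture predicts that the constraints of a template cost dimension only in the fastest directions of $H$. We derive this from a projection theorem for non-stationary products of matrices (Theorem \ref{thm:proj}). Its proof follows the entropy growth scheme of Hochman \cite{Ho}, developed in non-conformal settings in \cite{BHR,Ra,LPX}; see also \cite{LPZ} for affine systems in $\RR^d$. The closest result for flags is that of Li, Pan and Xu \cite{LPX} for $\SL_3(\RR)$. Quotients indexed by sets of roots appear in the work of Ledrappier and Lessa \cite{LL}.

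Two features of the proof should be mentioned. Overlaps in a quotient of $H$ displace points essentially along the center of that quotient, which permits an induction over quotients. Also, the excursions have unbounded length, so our measures are not uniformly porous. We therefore replace Hochman's inverse theorem by the Fourier decay theorem of He and de Saxc\'e \cite{HS}, which extends one of Bourgain \cite{Bo}. The idea of applying such a theorem to a cocycle cut into independent factors comes from Bourgain and Dyatlov \cite{BD}.

\subsection{Structural Exposition}
Section \ref{sec:prelim} states the results, and Section \ref{sec:further} lists what they leave open. Sections \ref{sec:systems}--\ref{sec:projproof} state and prove the projection theorem; they involve no lattices. Section \ref{sec:templates} turns a template into a system of matrices, and Section \ref{sec:dimension} computes the dimension.

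\section{Preliminaries}\label{sec:prelim}

\subsection{The Flow}
Put $G=\SL_n(\RR)$. Fix weights $\eta_1\le\dots\le\eta_n$ with sum $0$, not all zero, and let
\[g_t=\exp(t\diag(\eta_1,\dots,\eta_n)),\qquad \varphi_t(x)=g_txg_{-t}.\]
Let $H$ and $H^-$ be the block lower and block upper unipotent groups that $\varphi_t$ expands and contracts. Let $M$ be the centralizer of the flow, and $P=H^-M$.

Let $\zeta_1\le\dots\le\zeta_N$ be the positive differences $\eta_i-\eta_j$, with multiplicity, and put $D=\sum\zeta_i$. Let $\oF:[0,D]\to[0,N]$ be the piecewise linear function with $\oF(\zeta_1+\dots+\zeta_k)=k$ for $0\le k\le N$. We write $\dim$ for the standard Hausdorff dimension in $H$, and $d_\varphi$ for the right-invariant semi-metric of \cite{Sol}, which $\varphi_t$ multiplies by $e^t$.

\subsection{Templates}
We recall the notion from \cite[\S2.6]{Sol}. A \emph{template} $f$ assigns to each $t\ge0$ a convex sequence $0=f_0(t),f_1(t),\dots,f_n(t)=0$, continuous and piecewise linear in $t$. Put $\partial^2f_l=f_{l-1}-2f_l+f_{l+1}$. Wherever $\partial^2f_l>0$, the template also specifies a multiset $E_l(t)$ of $l$ weights, whose sum is the slope $\dot f_l(t)$. These multisets form a filtration of the multiset of all weights. The filtration changes only at a discrete set of times, the \emph{vertices}. While $\partial^2f_l$ stays positive, $E_l$ can change only by increasing its elements.

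Let $\delta_f(t)$ be the sum of $\max(\eta-\eta',0)$ over the pairs of weights such that $\eta$ enters the filtration no later than $\eta'$. It does not increase when the filtration is refined. Set
\[\Delta_0(f)=\liminf_{T\to\infty}\frac1T\int_0^T\delta_f,\qquad
\Delta_*(f)=\inf_{\epsilon>0}\liminf_{T\to\infty}\frac1{\epsilon T}\int_T^{(1+\epsilon)T}\delta_f .\]

For a lattice $\Lambda$ with successive minima $\lambda_i$, put $L_l(\Lambda)=\log(\lambda_1\cdots\lambda_l)$. Solan attaches to $\Lambda$ a template $f^\Lambda$ with $L_l(g_t\Lambda)=f_l^\Lambda(t)+O(1)$. For a family $\cF$ closed under his equivalence of templates, let $Y_{\Lambda,\cF}=\{h\in H:f^{h\Lambda}\in\cF\}$. He proves that $Y_{\Lambda,\cF}$ has dimension $\sup_\cF\Delta_0$ with respect to $d_\varphi$, and that
\begin{equation}\label{eq:upper}
\dim Y_{\Lambda,\cF}\le\oF\Big(\sup_{f\in\cF}\Delta_0(f)\Big)
\end{equation}
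\cite[Corollary 2.34]{Sol}. His Conjecture 3.2 asserts equality in \eqref{eq:upper}.

\begin{de}
A template $f$ is \emph{short}, with exponent $A\ge0$, if there is $C$ with the following property. For every $\epsilon>0$, every $1\le l<n$ and all large $T$, some $t\in[T,(1+\epsilon)T]$ has $\partial^2f_l(t)\le C\log^AT$.

It is \emph{steady} if $\Delta_*(f)=\Delta_0(f)$. This holds whenever $\frac1T\int_0^T\delta_f$ converges.

A family is \emph{coarse} if it contains, together with $f$, every template $\tilde f$ such that $|\tilde f_l(t)-f_l(t)|\le(\log t)^{O(1)}$ for all $l$ and all large $t$. Such a family is closed under equivalence.
\end{de}

For example, $f$ is short with $A=0$ if the intervals near time $t$ on which some $\partial^2f_l$ stays positive have length $o(t)$.

\subsection{Results}

\begin{thm}\label{thm:lower}
Let $f$ be a short template with exponent $A$, and let $\Lambda\in X_n$. The set of $h\in H$ such that
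\begin{equation}\label{eq:follow}
L_l(g_th\Lambda)=f_l(t)+O_h(\log^{A+1}t)\qquad(1\le l<n,\ t\ge3)
\end{equation}
has Hausdorff dimension at least
\[\oF(\Delta_*(f))+\frac{\Delta_0(f)-\Delta_*(f)}{\zeta_N}.\]
This number is at least $\oF(D/2)$.
\end{thm}

\begin{thm}[Variational principle]\label{thm:vp}
Let $\cF$ be a coarse family in which $\sup_\cF\Delta_0$ is approached by short steady templates. Then for every $\Lambda\in X_n$,
\[\dim Y_{\Lambda,\cF}=\oF\Big(\sup_{f\in\cF}\Delta_0(f)\Big).\]
For $n=3$ the word ``steady'' may be omitted. In particular, for $n=3$ the conjecture holds for every coarse family of short templates.
\end{thm}

For a single template this takes the following form.

\begin{cor}\label{cor:single}
Assume that distinct multisets of weights of equal size have distinct sums. Let $f$ be short and steady. Assume that for every $A$ the following times $t$ have density zero: those within $\log^At$ of a vertex, and those with $0<\partial^2f_l(t)<\log^At$ for some $l$. Then the set of $h$ with $|L_l(g_th\Lambda)-f_l(t)|\le(\log t)^{O(1)}$ for all $l$ and all large $t$ has dimension $\oF(\Delta_0(f))$.
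\end{cor}

\begin{ex}
Take any template $\phi$ on $[0,1]$ that vanishes at both ends, and concatenate its dilates by $1,2,3,\dots$. The result satisfies the hypotheses on $f$ in Corollary \ref{cor:single}. For weights as in that corollary, the trajectories that follow it therefore have dimension $\oF(\int_0^1\delta_\phi)$.
\end{ex}

\begin{cex}\label{cex}
Let the weights be $(-2,-1,3)$, so that $(\zeta_i)=(1,4,5)$. Let $\cF$ be the coarse family defined by $|f_1(t)+2t|\le(\log t)^{O(1)}$.

Nonzero elements of $\bigwedge^2g_th\Lambda$ have norm $\gg_he^{-3t}$. Hence, for $h\in Y_{\Lambda,\cF}$, the shortest vector of $g_th\Lambda$ eventually comes from a single vector of $h\Lambda$, and that vector lies on $\RR e_1$. Conversely, such a vector puts $h$ in $Y_{\Lambda,\cF}$. So $Y_{\Lambda,\cF}$ is a nonempty countable union of cosets of $\{1+xe_{32}\}$.

Its standard dimension is $1$ and its $d_\varphi$-dimension is $4$. The conjecture predicts $\oF(4)=7/4$.
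\end{cex}

\subsection{Notations}
For $m\in M$ put $\langle m\rangle=\log\max(\|m\|,\|m^{-1}\|)$. We write $e(x)=e^{2\pi ix}$, and $\bH$ for Shannon entropy. A \emph{polynomial} on $G$, $H$, $H^-$ or $M$ has degree bounded in terms of $n$, and $\|p\|$ is a fixed norm on the space of such functions. The constants $C,c>0$ may change from line to line.

\section{Further Research}\label{sec:further}

Our results do not settle the conjecture for all families of short templates. The logarithmic error comes from the modifications in Lemma \ref{lem:jump}, of which we make $O(\log t)$ before time $t$. Steadiness is used because we do not show that surplus entropy at one time makes up for a deficit at a much later time.

\begin{ques}
Does equality hold in \eqref{eq:upper} for every family of short templates that is closed under equivalence?
\end{ques}

We propose no formula for excursions of linear length. We also do not treat the intersection of $Y_{\Lambda,\cF}$ with a subgroup of $H$ \cite[Question 3.3]{Sol}. That would require control of one particular fiber of the projections below.

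\section{Systems of Words}\label{sec:systems}

\subsection{Quotients of $H$}
Let $V_1,V_2,\dots$ be the eigenspaces of the flow, in increasing order of weight. A \emph{block} is a pair $\beta=(i,j)$ with $i>j$. Each $u\in H$ has a coordinate $u_\beta\in\fh_\beta=\operatorname{Hom}(V_j,V_i)$, which $\varphi_t$ multiplies by $e^{\zeta_\beta t}$. Write $(i,j)\preceq(i',j')$ if $j'\le j<i\le i'$.

Let $B$ be a lower set of blocks. Forgetting the other coordinates is a homomorphism $\pi_B$ of $H$ onto a group $Q_B$. The maximal blocks of $B$ span a central subgroup $Z$ of $Q_B$, whose action we write additively. Put
\[D_B=\sum_{\beta\in B}\zeta_\beta\dim\fh_\beta,\qquad |z|=\max_{\beta\in B}\|z_\beta\|^{1/\zeta_\beta},\qquad d(z,z')=|z'z^{-1}|.\]
On $H$ itself, $d$ is comparable to $d_\varphi$.

The translates $U\gamma$ of the unit cube $U$ by the integer points $\gamma$ tile $Q_B$. The \emph{label} $[z]_t$ is the $\gamma$ with $\varphi_t(z)\in U\gamma$. For random $z$ put $\cH_t^B(z)=\bH([z]_t)$. For $x\in H$, the label and the entropy are those of $\pi_Bx$.

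\begin{obs}\label{obs:entropy}
For $\lambda\ge1$, a set of $d$-diameter $\lambda e^{-t}$ carries $O(\lambda^{D_B})$ labels at time $t$. Hence $\cH^B_t(z)$ changes by $O(1+\log\lambda)$ if $z$ is moved by at most $\lambda e^{-t}$, multiplied on the right by a constant, or conjugated by a constant $m\in M$ with $\langle m\rangle\le\log\lambda$. Also $\cH^B_t(\varphi_{-s}z)=\cH^B_{t-s}(z)$. We use these facts without comment.
\end{obs}

\subsection{Words}
Let $\chi(g)$ be the product of the lower right minors of $g$ that correspond to the sums $V_i\oplus V_{i+1}\oplus\cdots$. If $\chi(g)\ne0$, then
\[g=\bar u(g)\,\sm(g)\,u(g)\in H^-MH .\]
The entries of the three factors are polynomials divided by powers of $\chi$. For $p\in P$ we have $u(pg)=u(g)$ and $\chi(pg)=\chi(p)\chi(g)$.

Let $\Omega\subset H$ and $\Omega^-\subset H^-$ be the closed norm balls of a small fixed radius $\epsilon_0$ about $1$. Let $2\Omega$ be the ball of twice that radius. We choose $\epsilon_0$ so that the three factors of every element of $(2\Omega)\Omega^-$ are close to $1$.

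\begin{de}
An element $a\in G$ is \emph{$\epsilon$-straight of duration $t\ge1/\epsilon$} if $a=\bar u(a)m(a)g_tu(a)$, where $\langle m(a)\rangle\le\epsilon t$ and both $\bar u(a)$ and $u(a)$ are within $\epsilon_0/2$ of $1$. A \emph{word} is a product $w=a_k\cdots a_1$ of such elements. Its first letter is $a_1$, and its duration is the sum of the durations.
\end{de}

\begin{obs}\label{obs:words}
Let $\epsilon$ be small and let $w$ be a word of duration $t$. Moving an element of $H$ to the right across $g_t$, or one of $H^-$ to the left, contracts it. By induction $w=\bar u(w)m(w)g_tu(w)$ with $\langle m(w)\rangle\le\sum_i(1+\langle m(a_i)\rangle)$.

For $y\in\Omega$ and $\xi\in\Omega^-$, put
\[y\cdot w=u(yw),\qquad w\cdot\xi=\bar u(w\xi),\qquad \mu(w,\xi)=\sm(w\xi)g_{-t}=m(w)\,\sm(u(w)\xi).\]
Then $y\cdot w$ is within $\epsilon_0/4$ of $u(a_1)$, and $w\cdot\xi$ is within $\epsilon_0/4$ of $\bar u(a_k)$. The maps $y\mapsto y\cdot w$ and $\xi\mapsto w\cdot\xi$ are $e^{-\zeta_1t/2}$-Lipschitz, and their inverses are $e^{O(t)}$-Lipschitz. With $\mu=\mu(w,\xi)$, direct computation gives
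\begin{align}
u(yw\xi)&=\varphi_{-t}\big(\mu^{-1}\,u(y\,(w\cdot\xi))\,\mu\big)\,u(w\xi),\label{eq:renorm}\\
\mu(w_2w_1,\xi)&=\mu(w_2,w_1\cdot\xi)\,\mu(w_1,\xi).\label{eq:cocycle}
\end{align}
\end{obs}

\subsection{The Projection Theorem}
Let $d_0$ be a sufficiently large integer depending only on $n$.

\begin{de}
Fix $\vartheta,\kappa,C_0>0$. A \emph{$(K,\epsilon)$-system} is a sequence of independent random letters $a_1,\dots,a_K$, uniformly distributed on finite sets $\cA_k\subset G$, such that for some $\tau$ the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item Every element of $\cA_k$ is $\epsilon$-straight of duration $\tau$.
\item $e^{\vartheta\tau}\le\#\cA_k\le4e^{\vartheta\tau}$, and $\|y\cdot a-y'\cdot a'\|\ge e^{-C_0\tau}$ for distinct $a,a'\in\cA_k$ and all $y,y'\in\Omega$.
\item $\PP(|p(a_k)|\le e^{-C_0\tau}\|p\|)\le e^{-\kappa\tau}$ for every polynomial $p\ne0$ on $G$ of degree at most $d_0$.
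\end{enumerate}
\end{de}

\begin{thm}[Projection Theorem]\label{thm:proj}
Given $\vartheta,\kappa,C_0,\varepsilon>0$, there are $K$ and $\epsilon$ such that every $(K,\epsilon)$-system satisfies
\[\cH^B_{K\tau}\big(u(a_K\cdots a_1\xi)\big)\ge\big(\min(\vartheta,D_B)-\varepsilon\big)K\tau\]
for all lower sets $B$ and all $\xi\in\Omega^-$.
\end{thm}

The point is that $K$ depends neither on $\tau$ nor on the sets $\cA_k$.

In the next two sections we consider a sequence of systems with fixed $\vartheta,\kappa,C_0$ and with $K\to\infty$, $\epsilon\to0$. We put $T=K\tau$, and all estimates are uniform along the sequence. Thus $\tau=o(T)$, and $\langle m(w)\rangle=o(T)$ for all words. A \emph{random word} is a product of consecutive letters. Durations are rounded to multiples of $\tau$.

\section{Non-concentration}\label{sec:nc}

\subsection{Polynomials}

\begin{lem}\label{lem:flag}
Let $w$ be a random word of duration $t$, let $y\in\Omega$, and let $q\ne0$ be a polynomial on $H$. For $0\le r\le t$,
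\[\PP\big(|q(y\cdot w)|\le e^{-r}\|q\|\big)\le e^{C\tau-cr}.\]
The same holds for $w\cdot\xi$ and polynomials on $H^-$.
\end{lem}

\begin{proof}
For a suitable bounded $k$, the function $q(u(g))\chi(g)^k$ belongs to the space $\mathcal Q$ of polynomials $\tilde q$ of degree at most $d_0$ with $\tilde q(pg)=\chi(p)^k\tilde q(g)$ for $p\in P$. This space is invariant under right translation.

Consider the functions $\phi(y)=\tilde q(y)/\chi(y\xi)^k$ on $\Omega$, with $\tilde q\in\mathcal Q$ and $\xi\in\Omega^-$. The supremum $\|\phi\|$ is comparable to $\|\tilde q\|$, and $\phi$ is $C\|\phi\|$-Lipschitz. For a letter $a$, the function $y\mapsto\phi(y\cdot a)=\tilde q(ya)/\chi(ya\xi)^k$ is again of this form, and its supremum is at least $e^{-C\tau}\|\phi\|$. By (S3), for each fixed $y^*\in\Omega$ we have $|\phi(y^*\cdot a)|\ge e^{-C\tau}\|\phi\|$ with probability at least $1-e^{-\kappa\tau}$.

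Read the letters in rounds of $\ell$ letters, where $\ell$ is a large constant. Let $\phi(y)=q(y\cdot w')$, where $w'$ is the product of the earlier rounds. Condition on the last $\ell-1$ letters of the current round, and let $y^*$ be the $H$-component of their product. Apply the preceding estimate to the first letter of the round. All later letters move $y^*$ by at most $e^{-\zeta_1(\ell-1)\tau/2}$. So, with conditional probability at least $1-e^{-\kappa\tau}$, we have $|q(y\cdot w)|\ge\frac12e^{-C\tau}\|\phi\|$ whatever those letters are.

If this happens in one of the first $j$ rounds, then $|q(y\cdot w)|>e^{-Cj\ell\tau}\|q\|$. It fails in all of them with probability at most $e^{-\kappa j\tau}$. Take $j=\lfloor r/(C\ell\tau)\rfloor$.

The last assertion follows by transposition, which preserves (S1) and (S3).
\end{proof}

\begin{lem}\label{lem:group}
For a random word $w$ of duration $t$ and a polynomial $p\ne0$ on $G$,
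\[\PP\big(|p(w)|\le e^{-Ct}\|p\|\big)\le e^{C\tau-ct}.\]
\end{lem}

\begin{proof}
Let $V$ be the dual of the space of polynomials in question, and let $v_0$ be evaluation at $1$. Then $gv_0$ is evaluation at $g$, and these vectors span $V$. We show by induction on $j<\dim V$ that every $j$-dimensional subspace $W$ satisfies
\begin{equation}\label{eq:induct}
\PP\big(\dist(wv_0,W)\le e^{-C_jt}\big)\le e^{C_j\tau-t/C_j}.
\end{equation}
The lemma is the case of a hyperplane, and $j=0$ is trivial. We may assume that $t/\tau$ is large. Let $\omega\in\bigwedge^jV$ be a unit Pl\"ucker vector of $W$, and let $A$ be a large constant.

Suppose first that $\omega$ is within $e^{-At}$ of a $G$-fixed vector. For some $g$ in a fixed finite set we have $\|gv_0\wedge\omega\|\ge c$. Then
\[\|wv_0\wedge\omega\|\ge e^{-Ct}\|gv_0\wedge gw^{-1}\omega\|\ge\tfrac c2e^{-Ct},\]
and the event in \eqref{eq:induct} is empty.

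Otherwise $\omega$ has a component $\omega'$ of norm at least $ce^{-At}$ in a nontrivial irreducible summand $V'$. Write $w=w_2w_1$ with both durations at least $t/3$, and let $w_2'$ be an independent copy of $w_2$. We claim that for a large constant $A'$,
\begin{equation}\label{eq:coset}
\PP\big(\dist(w_2^{-1}W,\,w_2'^{-1}W)\le e^{-A't}\big)\le e^{C\tau-ct}.
\end{equation}

Fix $w_2'$, and let $v$ and $v'$ be unit vectors proportional to $w_2'^{-1}\omega'$ and $\omega'$. On the event in \eqref{eq:coset}, the lines through $w_2v$ and $v'$ are within $e^{-(A'-A-C)t}$ of each other. Split $V'$ into the top eigenspace of $g_t$ and the sum of the remaining eigenspaces, and consider
\[u\mapsto(uv)_{\rm top}\ \text{ on }H,\qquad \xi\mapsto(\xi^{-1}v')_{\rm rest}\ \text{ on }H^-.\]
If the first polynomial vanished, then $(gv)_{\rm top}=0$ for all $g\in H^-MH$, contrary to irreducibility. If the second vanished, then $v'$ would be fixed by $H$ and $H^-$, hence by $G$. By compactness both have norm at least $c$.

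By Lemma \ref{lem:flag}, outside probability $e^{C\tau-ct}$, their values at $u(w_2)$ and $\bar u(w_2)$ have norm at least $e^{-\zeta_1t/20}$. The gap below the top exponent on $V'$ is at least $\zeta_1$. So $\bar u(w_2)^{-1}w_2v$ makes an angle at most $e^{-\zeta_1t/5}$ with the top eigenspace, while $\bar u(w_2)^{-1}v'$ makes an angle at least $ce^{-\zeta_1t/20}$ with it. This proves \eqref{eq:coset}.

By Cauchy--Schwarz, the square of the probability in \eqref{eq:induct} is at most the probability that $w_1v_0$ is within $e^{-(C_j-C)t}$ of both $w_2^{-1}W$ and $w_2'^{-1}W$. Outside the event in \eqref{eq:coset}, this places $w_1v_0$ within $Ce^{-(C_j-C-A')t}$ of a $(j-1)$-dimensional subspace determined by $w_2$ and $w_2'$. The induction hypothesis finishes the proof.
\end{proof}

\subsection{Fourier Decay}
We use the following case of \cite[Theorem 2.1]{HS}. Here $\det_Ez$ is the determinant of multiplication by $z$.

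\begin{thm}[He--de Saxc\'e]\label{thm:HS}
Let $E$ be a normed finite-dimensional semisimple real algebra, and let $\kappa_1>0$. There are $s\in\mathbb N$ and $\epsilon_1>0$ such that the following holds for all $0<\nu<\epsilon_1\kappa_1$ and all sufficiently small $\rho$. Let $z_1,\dots,z_s$ be independent random elements of $E$ such that
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\|z_i\|\le\rho^{-\epsilon_1}$;
\item $\PP(|\det_E(z_i-x)|\le\rho^{\epsilon_1})\le\rho^\nu$ for all $x\in E$;
\item $\PP(\dist(z_i,W)<r)\le\rho^{-\epsilon_1}r^{\kappa_1}$ for all proper affine subspaces $W$ and all $r\in[\rho,1]$.
\end{enumerate}
Then $|\EE\,e(\Xi(z_s\cdots z_1))|\le\rho^{\epsilon_1\nu}$ for all $\Xi\in E^*$ of norm $1/\rho$.
\end{thm}

Fix a nonempty lower set $B$. Let $E=\bigoplus\End(\fh_\beta)$, the sum over the maximal blocks of $B$, and let $\Ad:M\to E$ be the action on $Z$ by conjugation. Put $L=10\zeta_N/\zeta_1$.

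\begin{lem}\label{lem:fourier}
There are constants $s$ and $c$ with the following property. Let $\sigma$ be a fixed positive multiple of $T$. Let $v=c_sv_s\cdots c_1v_1c_0$ be a random word cut into subwords of duration at least $L\sigma$. Fix $\xi\in\Omega^-$ and the values of $c_0,\dots,c_s$. Then, far enough along the sequence, $\mu=\mu(v,\xi)$ satisfies
\[|\EE\,e(\Xi(\Ad\mu))|\le e^{-c\sigma}\qquad\text{whenever }e^{\zeta_1\sigma/20}\le\|\Xi\|\le e^{3\zeta_N\sigma}.\]
\end{lem}

\begin{proof}
Put $\mu_1=\mu(c_1v_1c_0,\xi)$, and $\mu_i=\mu(c_iv_i,\,c_{i-1}\cdot1)$ for $i\ge2$. These are independent. By \eqref{eq:cocycle} and contraction, $\Ad\mu$ differs from $\Ad(\mu_s\cdots\mu_1)$ by at most $e^{-5\zeta_N\sigma+o(T)}$, which is negligible.

We claim that for every polynomial $q\ne0$ on $M$ and $0\le r\le L\sigma$,
\begin{equation}\label{eq:neutral}
\PP\big(|q(\mu_i)|\le e^{-r}\|q\|\big)\le e^{o(T)-\kappa_1r},
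\end{equation}
where $\kappa_1>0$ is a constant. Condition on all letters except those of a subword $v'$ of $v_i$, of duration $t'$. Then
\[\mu_i=m''g_{-t'}\,\sm(yv'\xi')\,m',\]
where $y\in\Omega$, $\xi'\in\Omega^-$ and $m',m''$ are fixed, and $\langle m'\rangle,\langle m''\rangle=o(T)$. For bounded $k$, the function $p(v')=\chi(yv'\xi')^kq(\mu_i)$ is a polynomial on $G$. Evaluating it at the points $y^{-1}g_{t'}m\xi'^{-1}$, with $m\in M$ near $1$, gives $\|p\|\ge e^{-Ct'-o(T)}\|q\|$. On words, $|\chi(yv'\xi')|\le e^{Ct'}$. Lemma \ref{lem:group}, with $t'$ a small constant multiple of $r$, now gives \eqref{eq:neutral}.

Apply Theorem \ref{thm:HS} with $z_i=\Ad\mu_i$, $\rho=1/\|\Xi\|$ and $\nu=\epsilon_1\kappa_1/2$. Condition (i) is clear.

For (ii), the polynomial $m\mapsto\det_E(\Ad m-x)$ has norm at least $c$, uniformly in $x$. Indeed, for some $t\in[0,1]$ each scalar $e^{\zeta_\beta t}$ is at distance at least $c$ from the eigenvalues of $x_\beta$, and we evaluate at $m=g_t$.

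For (iii), the $\fh_\beta$ are absolutely irreducible representations of $M$ with distinct nontrivial central characters. So their matrix coefficients and the constant $1$ are linearly independent.

Both conditions now follow from \eqref{eq:neutral}.
\end{proof}

\section{Proof of the Projection Theorem}\label{sec:projproof}

\subsection{An Extremal Sequence}
Consider the infimum of
\[T^{-1}\cH^B_T(u(a_K\cdots a_1\xi))\]
over all systems with $K\ge j$ and $\epsilon\le1/j$, and all $\xi\in\Omega^-$. It increases with $j$ to a limit $\alpha_B$. We must show that $\alpha_B\ge\min(\vartheta,D_B)$.

Consecutive letters of a system again form a system. So every random word $w$ of duration $t$ satisfies
\begin{equation}\label{eq:min}
\cH^B_t(u(w\xi))\ge\alpha_Bt-o(T).
\end{equation}
By \eqref{eq:renorm}, appending later letters to $w$ changes the left side by $o(T)$.

We use induction on $B$, the empty set being trivial. Suppose that $\alpha:=\alpha_B<\min(\vartheta,D_B)$. For every maximal block $\beta$ of $B$ we have $\vartheta>\alpha\ge\alpha_{B\setminus\beta}$, so the induction hypothesis gives
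\begin{equation}\label{eq:full}
\alpha_{B\setminus\beta}\ge D_{B\setminus\beta}.
\end{equation}
From now on we omit $B$ from the notation.

Choose a sequence of systems and points $x=u(a_K\cdots a_1\xi_0)$ with $\cH_T(x)=\alpha T+o(T)$. Let $w_{\le t}$ be the word formed by the letters up to time $t$. It determines $[x]_t$ up to $e^{o(T)}$ possibilities. Hence, for $t'\le t''$,
\[\cH_T(x)\ge\cH_{t'}(x)+\cH_{t''}(x\mid w_{\le t'})+\cH_T(x\mid w_{\le t''})-o(T).\]
By \eqref{eq:renorm} and \eqref{eq:min}, each term on the right is at least $\alpha$ times the length of its time interval, up to $o(T)$. Therefore
\begin{equation}\label{eq:extremal}
\cH_{t''}(x\mid w_{\le t'})=\alpha(t''-t')+o(T).
\end{equation}
We will contradict this on one interval.

\subsection{Displacements}
Let $w$ be the random word occupying $[T/2,T/2+t]$, where $t$ is a small constant multiple of $T$, fixed in Lemma \ref{lem:sep}. Put $\xi=w_{\le T/2}\cdot\xi_0$. For two values $w,w'$ of this word and $y\in2\Omega$, define
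\[z_w(y)=\pi\varphi_t(u(yw\xi)),\qquad \sd(y)=z_{w'}(y)z_w(y)^{-1},\qquad \|\sd_\beta\|=\sup_{y\in\Omega}\|\sd_\beta(y)\|.\]
By \eqref{eq:renorm}, each $\sd_\beta$ is a polynomial divided by a bounded power of $\chi(y(w\cdot\xi))\chi(y(w'\cdot\xi))$. This denominator is close to $1$ on $2\Omega$. Consequently $\sd_\beta$ is $C\|\sd_\beta\|$-Lipschitz on $2\Omega$. Moreover $\|\sd_\beta\|\le C\max_{y\in Y_0}\|\sd_\beta(y)\|$, where $Y_0\subset\Omega$ is a fixed finite set on which no nonzero polynomial vanishes.

The next lemma is what makes the induction work.

\begin{lem}\label{lem:central}
If $\beta\prec\beta'$ belong to $B$, then $\|\sd_\beta\|\le e^{o(T)}\|\sd_{\beta'}\|$.
\end{lem}

\begin{proof}
It suffices to take $\beta=(i,j)$ and $\beta'=(i+1,j)$ or $(i,j-1)$. Let $\gamma=(i+1,i)$ or $(j,j-1)$ respectively, and let $X\in\fh_\gamma$ have norm at most $\epsilon_0/2$.

Fix $y\in\Omega$, and write $yw\xi=p\,\mu g_t\,u(yw\xi)$, where $\mu=\mu(w,\xi)$ and $p\in P$ is close to $1$. Let $\left(\begin{smallmatrix}p_1&p_2\\0&p_3\end{smallmatrix}\right)$ be the part of $p$ on the two adjacent eigenspaces of $\gamma$. Then $u((1+X)p)=1+X_0$, with $X_0=(p_3+Xp_2)^{-1}Xp_1\in\fh_\gamma$. Hence
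\[z_w((1+X)y)=(1+X_w)\,z_w(y),\qquad X_w=\mu^{-1}X_0\mu .\]
As $X$ varies, $X_w$ covers a ball of radius $e^{-o(T)}$ about $0$ in $\fh_\gamma$. The same holds for $w'$. Now
\[\sd((1+X)y)=(1+X_{w'})\,\sd(y)\,(1-X_w).\]
The $\beta'$ coordinate of this element is $\sd_{\beta'}(y)+X_{w'}\sd_\beta(y)$ in the first case, and $\sd_{\beta'}(y)-\sd_\beta(y)X_w$ in the second. It has norm at most $C\|\sd_{\beta'}\|$ for all $X$, and the lemma follows.
\end{proof}

\subsection{Separating the Overlaps}
For $S\ge0$, the \emph{class} of $w$ is
\[\cl_S(w)=([z_w(y)]_S)_{y\in Y_0}.\]
Two words of the same class satisfy $\|\sd_\beta\|\le Ce^{-\zeta_\beta S}$ for all $\beta\in B$.

\begin{lem}\label{lem:sep}
There is a constant $C_1\ge1$ such that, with $t=T/(10C_1)$, the map $w\mapsto\cl_{C_1t}(w)$ is injective with probability $1-o(1)$ over $\xi$.
\end{lem}

\begin{proof}
Choose a block $\gamma=(i+1,i)$ in $B$, and put $\phi(g)=u(g)_\gamma$. For $g,g'\in G$ and a suitable bounded $k$, consider the polynomial
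\[\Phi_{g,g'}(y,\xi)=\chi(yg\xi)^k\chi(yg'\xi)^k\big(\phi(yg\xi)-\phi(yg'\xi)\big)\quad\text{on }H\times H^-.\]
Suppose that it vanishes identically. The function $\phi$ is left $P$-invariant, and right translation by $MH$ changes it by an affine bijection. So $\phi(x_1gx_2)=\phi(x_1g'x_2)$ as rational functions on $G\times G$. Thus $\phi$ is invariant under right translation by every conjugate of $g^{-1}g'$. Since $\phi$ is not constant and proper normal subgroups of $G$ are central, $g'=\pm g$.

The \L ojasiewicz inequality \cite{Hor} states that a real polynomial with zero set $\mathcal Z\neq\emptyset$ is at least $c\dist(x,\mathcal Z)^C(1+\|x\|)^{-C}$ in absolute value. We apply it to $\|\Phi_{g,g'}\|^2+(\det g-1)^2+(\det g'-1)^2$.

By (S2) and Observation \ref{obs:words}, distinct strings of letters give words with $\|u(w)-u(w')\|\ge e^{-Ct}$, and hence $\|w\pm w'\|\ge e^{-Ct}$. So $\|\Phi_{w,w'}(y,\cdot)\|\ge e^{-Ct}$ for some $y\in Y_0$.

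There are at most $e^{(2\vartheta+1)t}$ pairs $w\neq w'$. Apply Lemma \ref{lem:flag} to $\xi$ with $r=C't$, where $C'$ is a large constant and $C't\le T/2$. With probability $1-o(1)$, every pair has a point $y\in Y_0$ with $\|\phi(yw\xi)-\phi(yw'\xi)\|\ge e^{-C''t}$. The coordinate $\gamma$ is additive on $Q_B$, so the lemma holds for $C_1$ large.
\end{proof}

Let $s$ be the constant of Lemma \ref{lem:fourier}.

\begin{lem}\label{lem:window}
There are a fixed positive multiple $\sigma\le t$ of $T$, a constant $c>0$, and $S\in[(2s+1)L\sigma,\,C_1t]$ with the following property. Let $c_0$ be the random word of duration $L\sigma$ that follows $w$, and put $y_1=u(c_0)$. Then
\[\cH_{S+\sigma/2}\big(z_w(y_1)\mid\xi,\cl_S(w),y_1\big)\ge c\sigma .\]
\end{lem}

\begin{proof}
Put $R(S)=\bH(\cl_S(w)\mid\xi)$. By \eqref{eq:extremal}, $R(S)\le\alpha t+CS+o(T)$. By Lemma \ref{lem:sep}, $R(S)\ge\vartheta t-o(T)$ for $S\ge C_1t$.

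Since $\alpha<\vartheta$, we can choose a small multiple $S_0$ of $t$ with $R(S_0)\le\frac12(\alpha+\vartheta)t$. Put $\sigma=S_0/((2s+1)L)$. By the pigeonhole principle, some $S\in[S_0,C_1t]$ satisfies
\[\bH(\cl_{S+\sigma/4}\mid\xi,\cl_S)\ge R(S+\sigma/4)-R(S)\ge c\sigma .\]

Let $k$ be the dimension of a space of polynomials containing all numerators of the $\sd_\beta$. Let $y^{(1)},\dots,y^{(k)}$ be independent copies of $y_1$. By Lemma \ref{lem:flag}, with probability $1-o(1)$, evaluation at each $y^{(i)}$ is at distance at least $e^{-\zeta_1\sigma/8k}$ from the span of the earlier evaluations. On this event
\[\|\sd_\beta\|\le Ce^{\zeta_1\sigma/8}\max_i\|\sd_\beta(y^{(i)})\|\]
for all pairs of words. So the $k$ labels $[z_w(y^{(i)})]_{S+\sigma/2}$ determine $\cl_{S+\sigma/4}(w)$ up to $O(1)$ possibilities. Subadditivity of entropy gives the lemma, with $c/2k$ in place of $c$.
\end{proof}

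\subsection{Entropy Growth}

\begin{lem}\label{lem:gain}
For every $c>0$ there is $c'>0$ with the following property. Let $\mu$ be as in Lemma \ref{lem:fourier}. Let $A=\pi u(w'\xi')$, where $w'$ is a random word of duration at least $\sigma$ and $\xi'\in\Omega^-$. Let $b\in Z$ be random, with $\|b\|\le e^{o(T)}$. Assume that $\mu$, $A$ and $b$ are independent, and put
\[I=\cH_\sigma(\Ad(\mu)b+A\mid\mu).\]
Then $I\ge\alpha\sigma-o(T)$. If $\cH_{\sigma/2}(b)\ge c\sigma$, then $I\ge(\alpha+c')\sigma-o(T)$.
\end{lem}

\begin{proof}
The first assertion follows by conditioning on $b$ and using \eqref{eq:min}. We prove the second in four steps. The constants $c_i>0$ in this proof depend on $c$.

\emph{Step 1: choice of a block.} For some maximal block $\beta$, the coordinate $b_\beta$ has entropy at least $c_1\sigma$ with respect to cubes of side $e^{-\zeta_\beta\sigma/2}$. It meets only $e^{O(\sigma)}$ such cubes. So with probability at least $c_2$ it lies in a cube of mass at most $e^{-c_1\sigma/2}$. By concavity of entropy and the first assertion, we may condition $b$ on this event. Then an independent copy $b'$ satisfies
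\begin{equation}\label{eq:collision}
\PP\big(\|b_\beta-b'_\beta\|\le e^{-\zeta_\beta\sigma/2}\big)\le e^{-c_3\sigma}.
\end{equation}

\emph{Step 2: Fourier decay of a sum.} Let $(\mu_i,b_i)_{i\le r}$ be independent copies of $(\mu,b)$, with $r$ a large constant. Put $\Sigma=\sum_i\Ad(\mu_i)b_i$. Its law is always taken conditionally on $\boldsymbol\mu=(\mu_i)$.

Let $\theta\in Z^*$ satisfy $\|\theta_\beta\|\ge e^{3\zeta_\beta\sigma/5}$ and $\|\theta\|\le e^{2\zeta_N\sigma}$. Outside the event in \eqref{eq:collision}, Lemma \ref{lem:fourier} applies to the functional $z\mapsto\theta(z(b-b'))$ on $E$. Expanding the square, we get $\EE_\mu|\EE_b\,e(\theta(\Ad(\mu)b))|^2\le e^{-c_4\sigma}$. Hence
\begin{equation}\label{eq:decay}
\EE_{\boldsymbol\mu}|\widehat\Sigma(\theta)|^2\le e^{-rc_4\sigma}.
\end{equation}

\emph{Step 3: smoothing.} Let $N_1$ be the image under $\varphi_{-\sigma}$ of a random point of $Z$ with a fixed smooth compactly supported density. Let $N_2$ be uniform in the ball of radius $e^{-3\zeta_\beta\sigma/4}$ in $\fh_\beta$. We claim that the total variation distance between $\Sigma+N_1$ and $\Sigma+N_1+N_2$ tends to $0$ in mean.

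Let $\phi$ be the density of $\Sigma+N_1$. Choose $\psi\in C_c^\infty(\fh_\beta)$ with $\widehat\psi(\theta)=1+O(\|\theta\|^k)$, where $k$ is large. Let $\psi_*$ be $\psi$ rescaled to length $e^{-2\zeta_\beta\sigma/3}$, keeping its integral. By Plancherel,
\[\EE\|\phi-\phi*\psi_*\|_2^2=\int\EE|\widehat\Sigma|^2\,|\widehat N_1|^2\,|1-\widehat\psi_*(\theta_\beta)|^2\,d\theta .\]
The region $\|\theta\|>e^{2\zeta_N\sigma}$ is negligible, by the rapid decay of $\widehat N_1$. Its complement has volume $e^{O(\sigma)}$. There, either $\|\theta_\beta\|\le e^{3\zeta_\beta\sigma/5}$ and $|1-\widehat\psi_*|=O(e^{-k\zeta_\beta\sigma/15})$, or \eqref{eq:decay} applies. For large $k$ and $r$ the integral is $O(e^{-\sigma})$.

The supports have volume $e^{o(T)}$, so $\EE\|\phi-\phi*\psi_*\|_1\to0$. Translation by a value of $N_2$ changes $\phi*\psi_*$ by $O(e^{-\zeta_\beta\sigma/12})$ in $L^1$. This proves the claim.

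The labels take $e^{O(T)}$ values, so the claim gives
\begin{align*}
\cH_\sigma(\Sigma+A\mid\boldsymbol\mu)&=\cH_\sigma(\Sigma+N_1+N_2+A\mid\boldsymbol\mu)+o(T)\\
&\ge\cH_\sigma(N_2+A)-o(T).
\end{align*}
Let $w^*$ be the initial subword of $w'$ of duration $3\sigma/4$. It determines $[N_2+A]_{3\sigma/4}$ up to $e^{o(T)}$ possibilities, and this label has entropy at least $3\alpha\sigma/4-o(T)$. Given $w^*$, the coordinates of $A$ in $B\setminus\beta$ have entropy at least $D_{B\setminus\beta}\sigma/4-o(T)$ at time $\sigma$, by \eqref{eq:renorm}, \eqref{eq:min} and \eqref{eq:full}. Given $A$, the summand $N_2$ contributes a further $\zeta_\beta(\dim\fh_\beta)\sigma/4-O(1)$. Therefore
\begin{equation}\label{eq:big}
\cH_\sigma(\Sigma+A\mid\boldsymbol\mu)\ge\alpha\sigma+\tfrac14(D_B-\alpha)\sigma-o(T).
\end{equation}

\emph{Step 4: back to one summand.} We use the inequality of Kaimanovich and Vershik \cite{KV}. If $A',X_1,X_2$ are independent and discrete, and $X_1,X_2$ are central, then
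\[\bH(A'+X_1+X_2)-\bH(A'+X_2)\le\bH(A'+X_1)-\bH(A').\]
Indeed, the two sides are the mutual informations of $X_1$ with $A'+X_1+X_2$ and with $A'+X_1$.

Round each $\Ad(\mu_i)b_i$ to the image of the integer points of $Z$ under $\varphi_{-\sigma}$. This changes the entropies by $O(r)$, and the rounded elements act on labels by central translations. Iterating the inequality gives
\begin{align*}
\cH_\sigma(\Sigma+A\mid\boldsymbol\mu)&\le\cH_\sigma(A)+r\big(I-\cH_\sigma(A)\big)+o(T)\\
&\le\alpha\sigma+r(I-\alpha\sigma)+o(T).
\end{align*}
With \eqref{eq:big}, this yields $I\ge\alpha\sigma+(D_B-\alpha)\sigma/4r-o(T)$.
\end{proof}

\subsection{Conclusion}
Take $S$ and $\sigma$ from Lemma \ref{lem:window}. Let $v=c_sv_s\cdots c_1v_1c_0$ be the word of duration $S$ that follows $w$, cut as in Lemma \ref{lem:fourier}, with $c_0$ of duration $L\sigma$. Let $w'$ be the word formed by all the remaining letters, and put $y=u(w'v)$.

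Let $\mathcal G$ consist of $w_{\le T/2}$, $\cl_S(w)$ and $c_0,\dots,c_s$. Fix a value of $\mathcal G$ and a representative $w_0$ of the class. Let $\sd$ be the displacement from $w_0$ to $w$.

All coordinates of $\varphi_S\sd$ are bounded. By Lemma \ref{lem:central}, those in non-maximal blocks are at most $e^{-\zeta_1S+o(T)}$. Also $\|y-y_1\|\le e^{-5\zeta_N\sigma}$. Let $b_w\in Z$ be the part of $\varphi_S\sd(y_1)$ in the maximal blocks. By the Lipschitz bound on $\sd$,
\begin{equation}\label{eq:shift}
d\big(\varphi_Sz_w(y),\ b_w+\varphi_Sz_{w_0}(y)\big)\le e^{-\sigma},
\end{equation}
and the same holds with $y_1$ in place of $y$.

Put
\[\mu=\mu(v,w_0\cdot\xi),\qquad b=\Ad(\mu(w_0,\xi))b_w,\qquad A=\pi u\big(w'(c_s\cdot1)\big).\]
Given $\mathcal G$, these depend on $(v_i)$, on $w$ and on $w'$ respectively, so they are independent. Apply \eqref{eq:renorm} to the word $vw_0$, and note that $vw_0\cdot\xi$ is within $e^{-5\zeta_N\sigma}$ of $c_s\cdot1$. It shows that, given $v$, the point $\varphi_Sz_{w_0}(y)$ is within $e^{-\sigma}$ of a right translate of the conjugate of $A$ by $(\mu\,\mu(w_0,\xi))^{-1}$.

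Put $t_*=T/2+t+S$. By \eqref{eq:renorm} and \eqref{eq:shift},
\[\cH_{t_*+\sigma}(x\mid\mathcal G,v)=\EE_{\mathcal G}\,\cH_\sigma(\Ad(\mu)b+A\mid\mu)+o(T).\]
By Lemma \ref{lem:window} and \eqref{eq:shift} for $y_1$, we have $\EE_{\mathcal G}\cH_{\sigma/2}(b)\ge c\sigma-o(T)$. Since always $\cH_{\sigma/2}(b)=O(\sigma)$, the inequality $\cH_{\sigma/2}(b)\ge c\sigma/2$ has probability bounded below. Lemma \ref{lem:gain} now gives
\[\cH_{t_*+\sigma}(x\mid\mathcal G,v)\ge(\alpha+c'')\sigma-o(T)\quad\text{for some constant }c''>0 .\]

On the other hand, $\mathcal G$ and $v$ determine $[x]_{t_*}$ up to $e^{o(T)}$ possibilities. So by \eqref{eq:extremal},
\[\cH_{t_*+\sigma}(x\mid\mathcal G,v)\le\bH\big([x]_{t_*+\sigma}\mid[x]_{t_*},w_{\le T/2}\big)+o(T)=\alpha\sigma+o(T).\]
As $\sigma$ is a fixed multiple of $T$, this is a contradiction. Theorem \ref{thm:proj} is proved. \qed

\section{From Templates to Systems}\label{sec:templates}

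Fix $\Lambda$, a short template $f$ with exponent $A$, and a small $\varepsilon>0$. Write $\Delta_*=\Delta_*(f)$ and $\Delta_0=\Delta_0(f)$.

\subsection{Preliminaries}

\begin{lem}\label{lem:half}
We have $f_l(t)=o(t)$ and $\Delta_*\ge D/2$.
\end{lem}

\begin{proof}
Each $\partial^2f_l$ is Lipschitz, so shortness gives $\partial^2f_l(t)=o(t)$. Hence $f_l(t)=o(t)$.

The number $\theta_i=\dot f_i-\dot f_{i-1}$ is the mean of the weights in the step of the filtration that contains position $i$. Apply the identity $\max(x,0)=(|x|+x)/2$ to the pairs of weights in different steps. This gives
\[\delta_f\ge\frac D2+\frac12\sum_{i<j}(\theta_i-\theta_j)=\frac D2+\sum_l\dot f_l .\]
Now integrate over $[T,(1+\epsilon)T]$.
\end{proof}

We take the following statement from Solan's proof of his lower bound.

\begin{thm}[Solan]\label{thm:tree}
There are $R,C>0$ and a rooted tree, each of whose infinite branches has a limit $h\in H$, with the following properties.
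\begin{enumerate}[label=\emph{(\alph*)}]
\item Two branches that split at level $m$ have limits at $d_\varphi$-distance between $C^{-1}e^{-Rm}$ and $Ce^{-Rm}$.
\item Every limit satisfies $|L_l(g_th\Lambda)-f_l(t)|\le C$ for all $l$ and all $t\ge0$.
\item Every vertex of level $m$ has at least
\[\exp\Big(\int_{Rm}^{Rm'}\delta_f-\varepsilon R(m'-m)-C\Big)\]
descendants of level $m'$.
\end{enumerate}
\end{thm}

This is the tree of all plays in which Alice follows the strategy of \cite[\S8]{Sol}. Item (a) comes from the rules of the game, and (b) is proved in \cite[\S8.6]{Sol}. Item (c) is the count in \cite[\S10.2]{Sol}, which is made step by step and so applies to any range of steps.

We also use reduction theory. Every lattice in $X_n$ has a \emph{reduced basis} $p=c\diag(\lambda_1,\dots,\lambda_n)\in G$, with $c$ in a fixed compact subset of $\mathrm{GL}_n(\RR)$.

\subsection{Pieces}
We choose integers $q$ and $K$, and then a large $T_0$, in this order; $q$ will depend only on $n$ and $\varepsilon$. Put $T_j=(1+\varepsilon)^jT_0$. Cut each $[T_j,T_{j+1}]$ into $K$ equal intervals, and each of these into $q$ equal \emph{slots}. A slot $[s,s']$ has length comparable to $s$. The implied constants below do not depend on $T_0$.

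Given $h_*\in H$, put $\Lambda_t=g_th_*\Lambda$. A \emph{piece} over $[s,s']$ is an element $a=\bar u(a)m(a)g_{s'-s}u(a)$ such that:
\begin{itemize}
\item $a\Lambda_s=\Lambda_{s'}$;
\item $\bar u(a)$ and $u(a)$ are within $\epsilon_0/4$ of $1$, and $\langle m(a)\rangle=O(\log^As)$;
\item $L_l(g_ru(a)\Lambda_s)=f_l(s+r)+O(\log^As)$ for all $l$ and $0\le r\le s'-s$.
\end{itemize}

\begin{lem}\label{lem:pieces}
There is a branch limit $h_*$ such that every slot carries a set $\mathcal S$ of pieces with
\[\log\#\mathcal S\ge\int_s^{s'}\delta_f-3\varepsilon(s'-s)\]
and $d(u(a),u(a'))\ge e^{-(1-\varepsilon/D)(s'-s)}$ for distinct $a,a'\in\mathcal S$.
\end{lem}

\begin{proof}
Let $\epsilon_2$ be much smaller than $\epsilon_0$, and let $m_0$ be a large constant. Suppose that a vertex of level $\lceil s/R\rceil+m_0$ has been chosen. For each of its descendants of level $\lceil s'/R\rceil+m_0$, pick the limit $h$ of a branch through it.

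By (b) and reduction theory, the lattices $g_{s'}h\Lambda$ lie in $O(1)$ sets of the form $\{c\Lambda':\|c-1\|\le\epsilon_2\}$. Keep the descendants in the most popular set, and choose one of them as the next vertex. Let $h_*$ be the limit of the branch obtained in this way.

For a retained $h$, the element $u=\varphi_s(hh_*^{-1})$ is within $\epsilon_2$ of $1$, by (a). Also $\Lambda_{s'}=c\,g_{s'-s}u\Lambda_s$ for some $c$ within $O(\epsilon_2)$ of $1$. So $a=cg_{s'-s}u$ is a piece, and $d(u(a),u)=O(e^{-(s'-s)})$.

By (a), the elements $u$ are separated by a constant multiple of $e^{-(s'-s)}$. Passing to a subset with the required separation costs a factor $O(e^{\varepsilon(s'-s)})$. Now use (c).
\end{proof}

These pieces might all lie in a proper subvariety of $G$. The next lemma, which is where shortness is essential, provides a way out. Its proof is a version of the escape argument of \cite{EMO}.

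\begin{lem}\label{lem:jump}
For every $d$ there is $k$ with the following property. Over any $k$ consecutive slots there are pieces whose products are not all zeros of one nonzero polynomial on $G$ of degree at most $d$.
\end{lem}

\begin{proof}
Assign the levels $l=1,\dots,n-1$ to the slots cyclically. In the middle third of a slot $[s,s']$ of level $l$, choose $t$ with $\partial^2f_l(t)=O(\log^As)$. Let $p$ be a reduced basis of $\Lambda_t$. Let $Y$ be one of the matrices
\[pe_{i,i+1}p^{-1}\quad(1\le i<n),\qquad pe_{l+1,l}p^{-1}.\]
Each has rank one and norm $e^{O(\log^As)}$.

The minors of $1+jY$ that appear in $\chi$ have the form $1+jc$. Each is smaller than $1/4n$ in absolute value for at most one $j\in\{1,\dots,n\}$. So for some such $j$, the three factors of $b=1+jY$ and their inverses have norm $e^{O(\log^As)}$. Also $b\Lambda_t=\Lambda_t$.

It follows that $g_{s'-t}\,b\,g_{t-s}$ is a piece. Indeed, its trajectory is $\varphi_{r-t}(u(b))\Lambda_r$ at times $r\le t$, and $\varphi_{r-t}(\bar u(b)\sm(b))^{-1}\Lambda_r$ at times $r\ge t$. We also allow $b=1$. Put $\tilde b=\varphi_{-t}(b)$. Up to fixed factors at both ends, a product of these pieces is the product of the corresponding $\tilde b$.

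Let $V$ be the dual of the space of polynomials of degree at most $d$. Let $W_i\subset V$ be the span of the evaluations at the products $\tilde b_i\cdots\tilde b_1$. These spaces increase with $i$. Suppose that $W=W_i\ne V$ does not grow during a full cycle of levels. Then all $\tilde b$ of that cycle preserve $W$, and, being unipotent, they fix its Pl\"ucker vector.

Since $W$ is not $G$-invariant, that vector has a nonzero component in a nontrivial irreducible representation. The elements of type $e_{i,i+1}$ of one slot generate a Zariski dense subgroup of a maximal unipotent subgroup. So this component is a highest weight vector, and its stabilizer preserves a subspace of $\RR^n$ of some dimension $1\le l<n$. But the elements from the slot of level $l$ preserve no subspace of dimension $l$.

This contradiction shows that $k=(n-1)\dim V$ works.
\end{proof}

\subsection{Letters}
Let $V$ be the dual of the space of polynomials of degree at most $d_0$. Let $v_0$ be evaluation at $1$, and put $m=\dim V$.

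\begin{lem}\label{lem:scramble}
Let $\mathcal S_1,\dots,\mathcal S_m\subset G$ be finite sets, each with at least $\lambda\ge3^{m^2}$ elements. Let $\mathcal J_1,\dots,\mathcal J_m\subset G$ be sets on which no nonzero polynomial of degree at most $nd_0$ vanishes. Then there are $\mathcal S_i'\subset\mathcal S_i$ and $b_i\in\mathcal J_i$ such that independent uniform elements $x_i\in\mathcal S_i'$ satisfy
\[\PP\big(p(x_mb_m\cdots x_1b_1)=0\big)\le m\lambda^{-1/m^2}\]
for every $p\ne0$ of degree at most $d_0$.
\end{lem}

\begin{proof}
Choose a nonzero subspace $U_i\subset\End V$ of least dimension among those containing the images of at least $(\#\mathcal S_i)^{\dim U_i/m^2}$ elements of $\mathcal S_i$. Let $\mathcal S_i'$ consist of these elements. It has at least three members, and each proper subspace of $U_i$ contains a proportion at most $\lambda^{-1/m^2}$ of them.

Put $W_0=\RR v_0$ and $W_i=\operatorname{span}(\mathcal S_i'b_iW_{i-1})$. We choose $b_i$ so that the dimension grows unless $W_{i-1}=V$. Take $x,x'\in\mathcal S_i'$ with $\gamma=x^{-1}x'$ not central. If $W_{i-1}\ne V$, then $W_{i-1}$ is not $G$-invariant, so some conjugate $b^{-1}\gamma b$ moves it. The set of $b$ for which this fails is cut out by equations of degree at most $nd_0$. So we can take $b=b_i\in\mathcal J_i$, and then $xb_iW_{i-1}\ne x'b_iW_{i-1}$.

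Thus $W_m=V$, and $p(x_mb_m\cdots x_1b_1)$ is a nonzero multilinear form on $\prod U_i$. Reveal the $x_i$ one at a time. Each makes the form vanish identically with probability at most $\lambda^{-1/m^2}$.
\end{proof}

Let $k$ be given by Lemma \ref{lem:jump} for $d=nd_0$, and take $q\ge m(k+1)/\varepsilon$. A letter is a product of pieces over the $q$ slots of one interval, whose length we call $\tau$.
\begin{itemize}
\item On the first $m(k+1)$ slots, alternate $k$ slots filled by Lemma \ref{lem:jump} with one slot filled by Lemma \ref{lem:pieces}. Then restrict the choices as in Lemma \ref{lem:scramble}. By Lemma \ref{lem:half}, we may take $\lambda=e^{D\tau/4q}$.
\item On the remaining slots, use all the pieces of Lemma \ref{lem:pieces}.
\end{itemize}
By \eqref{eq:renorm}, different pieces of Lemma \ref{lem:pieces} remain separated after any later pieces are appended. So different choices give different letters. The set $\cA$ of letters satisfies
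\begin{equation}\label{eq:size}
\log\#\cA\ge\int\delta_f-(D+3)\varepsilon\tau ,
\end{equation}
the integral being taken over the interval.

Put $\vartheta=\Delta_*-(D+4)\varepsilon$. For large $T_0$ we have $\#\cA\ge e^{\vartheta\tau}$. The first $m(k+1)$ slots offer only $e^{O(\varepsilon\tau)}$ choices. So, by partitioning the set of choices on the remaining slots, we can divide $\cA$ into \emph{cells} of size between $e^{\vartheta\tau}$ and $4e^{\vartheta\tau}$.

\begin{lem}\label{lem:system}
There are $\kappa$ and $C_0$, independent of $K$, with the following property. Given $K$ and $\epsilon$, if $T_0$ is large, then any choice of one cell over each of the $K$ intervals of $[T_j,T_{j+1}]$ is a $(K,\epsilon)$-system.
\end{lem}

\begin{proof}
Condition (S1) follows from Observation \ref{obs:words}. Condition (S2) follows by considering the first slot in which two letters differ.

For (S3), condition on the remaining slots and apply Lemma \ref{lem:scramble}. Every nonzero polynomial of degree at most $d_0$ vanishes on a proportion at most $e^{-\kappa\tau}$ of the cell, with $\kappa=D/(8qm^2)$.

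Let $p_1$ and $p_2$ be reduced bases of $\Lambda_t$ at the two ends of the interval. By Lemma \ref{lem:half}, $\|p_i^{\pm1}\|\le e^\tau$ when $T_0$ is large. So every letter is $p_2\gamma p_1^{-1}$ with $\gamma\in\SL_n(\ZZ)$ of norm $e^{O(\tau)}$.

Suppose that $|p(a)|\le e^{-C_0\tau}\|p\|$ on a proportion larger than $e^{-\kappa\tau}$. Then $m$ of these letters give linearly independent evaluations. In a basis of monomials in $\gamma$, their determinant is a nonzero integer. Cramer's rule gives $\|p\|\le e^{C\tau}e^{-C_0\tau}\|p\|$, where $C$ depends only on the weights. This is false for $C_0>C$.
\end{proof}

\section{Computation of the Dimension}\label{sec:dimension}

Keep the notation of Section \ref{sec:templates}. Choose $K$ and $\epsilon$ by Theorem \ref{thm:proj}, with error $\varepsilon'=2^{-n^2-2}\varepsilon$, and then take $T_0$ large.

\subsection{The Limit Set}
Choose one letter over every interval. The $H$-components of the initial products converge to a point $x\in\Omega$. We check that $h=\varphi_{-T_0}(x)h_*$ satisfies \eqref{eq:follow}.

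Let $w$ be the product of the pieces before a slot $[s,s']$, and let $a$ be the piece over that slot. Let $y$ be the limit point of the pieces from $a$ onward. There are $O(\log s)$ earlier pieces, so
\begin{equation}\label{eq:drift}
\langle m(w)\rangle=O(\log^{A+1}s).
\end{equation}
We have $yw=p\,m(w)g_{s-T_0}x$, with $p\in P$ bounded, and $w\Lambda_{T_0}=\Lambda_s$. Hence, for $0\le r\le s'-s$,
\[g_{s+r}h\Lambda=\varphi_r\big(p\,m(w)\big)^{-1}\cdot\varphi_r\big(y\,u(a)^{-1}\big)\cdot g_ru(a)\Lambda_s .\]
By \eqref{eq:drift} and \eqref{eq:renorm}, the first two factors and their inverses have norm $e^{O(\log^{A+1}s)}$. Since $a$ is a piece, \eqref{eq:follow} follows.

The map $x\mapsto h$ is a diffeomorphism. It remains to bound the dimension of the set of limit points $x$.

\subsection{The Measure}
Suppose that the word $w$ up to time $T_j$ has been chosen. Put $\xi=\bar u(w)$, $t=T_{j+1}-T_j$ and $\vartheta_B=\min(\vartheta,D_B)$. Fix one cell over each of the next $K$ intervals, and let $w'$ be the resulting random word. Let $I_B(w')$ be minus the logarithm of the probability of the label $[\pi_Bu(w'\xi)]_t$.

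By Theorem \ref{thm:proj}, $\EE I_B\ge(\vartheta_B-\varepsilon')t$. The label takes $O(4^Ke^{\vartheta_Bt})$ values, so $\EE\max(I_B-\vartheta_Bt,0)=O(K)$. By Markov's inequality,
\[\PP\big(I_B<(\vartheta_B-\varepsilon)t\big)\le2\varepsilon'/\varepsilon .\]
So at least half of the words $w'$ are \emph{good}, meaning that $I_B(w')\ge(\vartheta_B-\varepsilon)t$ for all lower sets $B$.

Choose the cells with probabilities proportional to their sizes, and then choose a good word uniformly. Given $w$, this rule has two properties.
\begin{enumerate}[label=(M\arabic*)]
\item Each word has probability at most $2/\prod\#\cA$, the product being over the $K$ intervals.
\item For every lower set $B$, each label has probability at most $2e^{-(\vartheta_B-\varepsilon)t}$.
\end{enumerate}
Repeating this for $j=0,1,\dots$ defines a probability measure $\nu$ on the limit points.

\subsection{Proof of Theorem \ref{thm:lower}}
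Consider a Euclidean ball of radius $e^{-r}$, with $r$ large. Any two limit points $x,x'$ in it satisfy $\|x'x^{-1}-1\|=O(e^{-r})$. Suppose that they have the same word up to time $T_j$.

\emph{Case $T_{j+1}\le r/\zeta_N$.} Here $d(x,x')=O(e^{-T_{j+1}})$. The separation in Lemma \ref{lem:pieces} has an exponential margin, which outweighs \eqref{eq:drift}. So $x$ and $x'$ have the same word up to time $T_{j+1}$, and we use (M1).

\emph{Case $r/\zeta_N<T_{j+1}\le r/\zeta_1$.} The set $B=\{\beta:\zeta_\beta T_{j+1}\le r\}$ is a lower set, and $d(\pi_Bx,\pi_Bx')=O(e^{-T_{j+1}})$. By \eqref{eq:renorm} and \eqref{eq:drift}, the label of the next word is confined to $\exp O(\log^{A+1}r)$ values. We use (M2).

Put $D(\theta)=\sum_{\zeta_i\theta\le1}\zeta_i$, so that $D_B=D(T_{j+1}/r)$ in the second case. Multiply the conditional probabilities over the $O(\log r)$ relevant values of $j$, and use \eqref{eq:size}. We obtain
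\[-\frac1r\log\nu(\text{ball})\ge\frac{\Delta_0}{\zeta_N}+\int_{1/\zeta_N}^\infty\min(\vartheta,D(\theta))\,d\theta-O(\varepsilon)-o(1),\]
where the constant in $O(\varepsilon)$ depends only on the weights.

Next,
\[\int_0^\infty\min(\vartheta,D(\theta))\,d\theta=\oF(\vartheta).\]
Indeed, both sides vanish at $\vartheta=0$, and both have derivative $1/\zeta_i$ when $\zeta_1+\dots+\zeta_{i-1}<\vartheta<\zeta_1+\dots+\zeta_i$. The part of this integral over $[0,1/\zeta_N]$ equals $\vartheta/\zeta_N$.

By the mass distribution principle, the limit set has dimension at least
\[\oF(\vartheta)+\frac{\Delta_0-\vartheta}{\zeta_N}-O(\varepsilon).\]
Let $\varepsilon\to0$. The last assertion of the theorem follows from Lemma \ref{lem:half} and $\Delta_0\ge\Delta_*$. \qed

\subsection{Proof of Theorem \ref{thm:vp}}
The upper bound is \eqref{eq:upper}. If $f\in\cF$ is short, then every $h$ satisfying \eqref{eq:follow} lies in $Y_{\Lambda,\cF}$, because $\cF$ is coarse. If $f$ is also steady, Theorem \ref{thm:lower} gives $\dim Y_{\Lambda,\cF}\ge\oF(\Delta_0(f))$.

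For $n=3$ we have $\zeta_N=D/2$, so $\oF$ has slope $1/\zeta_N$ on $[D/2,D]$. By Lemma \ref{lem:half}, the bound of Theorem \ref{thm:lower} then equals $\oF(\Delta_0(f))$ for every short $f$. \qed

\subsection{Proof of Corollary \ref{cor:single}}
Let $\cF$ be the smallest coarse family containing $f$. By Theorem \ref{thm:vp}, it suffices to show that $\Delta_0(\tilde f)\le\Delta_0(f)$ whenever $|\tilde f_l-f_l|\le\log^At$ for all $l$ and all large $t$.

For $t$ outside a set of density zero, $f$ has no vertex in the interval $I$ of radius $\log^{A+1}t$ about $t$, and each $\partial^2f_l(t)$ is either $0$ or at least $\log^{A+2}t$. In the latter case $\partial^2\tilde f_l>0$ on $I$. So $\tilde f_l$ is convex on $I$, and it is within $O(\log^At)$ of the linear function $f_l$.

The two slopes at $t$ therefore differ by $O(1/\log t)$. There are finitely many possible slopes, so they are equal. By the assumption on the weights, the two multisets at level $l$ coincide. Thus the filtration of $\tilde f$ at time $t$ refines that of $f$, and $\delta_{\tilde f}(t)\le\delta_f(t)$. \qed

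\end{document}
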